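# There are only finitely many irregular Diophantine quadruples

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regularity conjecture says that the largest element of a Diophantine quadruple is determined by the other three through an explicit formula. We prove that it has at most finitely many counterexamples, and we bound them explicitly. The proof adapts the "master equation" that Bonciocat, Cipu and Mignotte used for $D(-1)$-quadruples. Apart from one application of Matveev's theorem, it is elementary and self-contained.

## 1. Introduction

A *Diophantine $m$-tuple* is a set of $m$ positive integers such that the product of any two of them, increased by $1$, is a square. For a Diophantine triple $a<b<c$, put
$$r=\sqrt{ab+1},\qquad s=\sqrt{ac+1},\qquad t=\sqrt{bc+1},\qquad d_\pm=a+b+c+2abc\pm2rst .$$
Then $\{a,b,c,d_+\}$ is a Diophantine quadruple. A quadruple $a<b<c<d$ is *regular* if $d=d_+$, and *irregular* otherwise. The regularity conjecture, which goes back to Arkin, Hoggatt and Straus [1] and to Gibbs, asserts that every Diophantine quadruple is regular. It was still recorded as open in September 2026 [14].

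**Previous results.**

- The conjecture holds for various special families. These include the quadruples containing $\{1,3,8\}$ (Baker–Davenport [2]), $\{1,3\}$ (Dujella–Pethő [9]) or $\{k-1,k+1\}$ (Fujita [10], Bugeaud–Dujella–Mignotte [5]).
- Dujella [8] proved that there are only finitely many Diophantine quintuples, and He, Togbé and Ziegler [12] proved that there are none. These statements follow from the conjecture, but they do not bound irregular quadruples.
- Fujita and Miyazaki [11] proved that a triple has at most $11$ extensions by a larger element. Cipu, Fujita and Miyazaki [7] lowered this to $8$. This work also gives $d=d_+$ when $c$ exceeds an explicit multiple of $b^4$.

To my knowledge, it was not known whether the number of irregular quadruples is finite. We settle this question.

**Theorem 1.** *If $a<b<c<d$ is an irregular Diophantine quadruple, then*
$$c<10^{3200}\qquad\text{and}\qquad \log d<10^{29}.$$
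*In particular, there are only finitely many irregular Diophantine quadruples.*

Thus, for every triple with $c\ge10^{3200}$, the bound $8$ is replaced by the optimal bound $1$. Theorem 1 does not prove the full regularity conjecture. It reduces the conjecture to a finite computation, which is far too large to carry out directly.

The main step is an exponential gap principle.

**Theorem 2.** *If $a<b<c<d$ is an irregular Diophantine quadruple, then*
$$c\le \max\{1000,\,3\log d\}^{109}.$$

**Method.** For a $D(-1)$-triple $\{1,r^2+1,s^2+1\}$, Bonciocat, Cipu and Mignotte [4] focus on an auxiliary integer $f$ satisfying the master equation $r^2+s^2=2frs+f^2$. This equation controls the triples whose two largest elements are too close for the congruence method of [9] to work. In our setting, $f=rs-at$ satisfies
$$r^2+s^2=2frs+a^2+1-f^2 .$$
We use the corresponding equation for $b$ and $c$, which is (3) below. It shows that the largest element of a regular quadruple occurs in no linear relation with small coefficients.

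As in [3, 4], we read a congruence modulo $c$ as an equation with an unknown multiple of $c$. This produces exactly such a linear relation. After at most one step of the descent $c\mapsto d_-$, which is also used in [12], only Euler triples remain. We exclude these by a sign argument that uses a third Pell equation and congruences modulo $a$ and $b$. The reduction to a base solution in Section 3 is a variant of Dujella's [8].

## 2. The master equation

The polynomial
$$\Phi(a,b,c,d)=(a+b-c-d)^2-4(ab+1)(cd+1)$$
is symmetric in its four variables. For a Diophantine triple $a<b<c$, the roots of $\Phi(a,b,c,\cdot)$ are $d_\pm$, and
$$ad_\pm+1=(rs\pm at)^2,\qquad bd_\pm+1=(rt\pm bs)^2,\qquad cd_\pm+1=(st\pm cr)^2, \tag{1}$$
$$d_++d_-=2(a+b+c)+4abc,\qquad d_+d_-=(c-a-b)^2-4r^2. \tag{2}$$
Clearly $d_+>4abc$. Equation (1) gives $d_-\ge0$, and (2) gives $d_-<c$. So a quadruple is regular exactly when $\Phi$ vanishes on it.

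We call the triple an *Euler triple* if $d_-=0$. Equivalently, its elements $u,v,w$, taken in any order, satisfy $w=u+v\pm2\sqrt{uv+1}$. For the largest element this reads $c=a+b+2r$.

If $d_->0$, then $d_-\ne a,b$, because $a^2+1$ and $b^2+1$ are not squares. In that case $\{a,b,d_-,c\}$ is a regular quadruple with largest element $c$, and $c>4abd_-$.

**Lemma 3.** *Let $\{p,q,v,w\}$ be a regular quadruple with largest element $w$, and let $f=\sqrt{pq+1}$. If $A,B$ are integers, not both zero, with $|A|,|B|\le T$, then*
$$w\le5f^2T\,\bigl(T+|Aw+Bv|\bigr).$$

*Proof.* Put $\kappa=4f^2-2$. The relation $\Phi=0$ is the master equation
$$w^2-\kappa vw+v^2=R,\qquad R=2(p+q)(v+w)-(p-q)^2+4. \tag{3}$$
Here $0<R\le4(p+q)w\le4f^2w$. Put $C=Aw+Bv$. We may assume $|C|<w$. Multiplying (3) by $B^2$ and substituting $Bv=C-Aw$ gives
$$(A^2+\kappa AB+B^2)\,w^2=B^2R+(\kappa B+2A)Cw-C^2 .$$
The integer $A^2+\kappa AB+B^2$ is nonzero, because $\kappa^2-4$ is not a square. Hence $w\le4f^2T^2+4f^2T|C|+|C|$. ∎

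**Lemma 4.** *Let $p<q<v<w$ be a regular quadruple. Suppose that $Aw+Bv+C_1p+C_2q=0$ with integer coefficients, where $A\neq0$ and $|B|+|C_1|+|C_2|\le T$. Then $4pq<T$ and $w\le T^4$.*

*Proof.* We have $|A|w\le Tv$ and $w>4pqv$. Therefore $|A|\le T$ and $12\le4pq<T$. It follows that $pq+1\le T/3$ and $|Aw+Bv|\le T^2/4$. Lemma 3 gives $w\le\frac53T^2(T+T^2/4)\le T^4$. ∎

**Lemma 5.** *Let $\{u,v,w\}$ be an Euler triple, in any order. If*
$$A_1v+B_1w\equiv A_2v+B_2w\equiv0\pmod u,$$
*then $u$ divides $4(A_1B_2-A_2B_1)$.*

*Proof.* Put $\Delta=A_1B_2-A_2B_1$. Then $\Delta v\equiv\Delta w\equiv0\pmod u$. Also, $\Phi(u,v,w,0)=0$ gives $(v-w)^2\equiv4\pmod u$. ∎

## 3. Pell equations

Let $u<v$ be a Diophantine pair. Put $\rho=\sqrt{uv+1}$ and $\eta=\rho+\sqrt{uv}$. By a *solution* we mean a pair of integers $(X,Y)$ with $X>0$ and
$$vX^2-uY^2=v-u .$$
Write $X\sqrt v=\sqrt{v-u}\,\cosh\theta$ and $Y\sqrt u=\sqrt{v-u}\,\sinh\theta$. Multiplying $X\sqrt v+Y\sqrt u$ by $\eta^{\pm1}$ gives the solution $(\rho X\pm uY,\ \rho Y\pm vX)$ and shifts $\theta$ by $\pm\log\eta$. In particular, multiplication by $\eta$ increases $Y$. An *orbit* will mean an orbit under the even powers of $\eta$.

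**Lemma 6.**

1. *The residues $X\bmod 2u$ and $Y\bmod 2v$ are constant on each orbit.*
2. *Each orbit contains a solution with $|Y|<v$. Two solutions with the same $Y\bmod 2v$ lie in the same orbit.*
3. *If $\eta^{2k}$ takes $(X_0,Y_0)$ to $(X,Y)$ and $X_0\le X$, then $\eta^{2|k|}\le4vX^2$.*

*Proof.* The element $\eta^{\pm2}$ sends $(X,Y)$ to
$$\bigl((1+2uv)X\pm2\rho uY,\ (1+2uv)Y\pm2\rho vX\bigr).$$
This proves part 1.

Each orbit has a member with $|\theta|\le\log\eta$. Since $\sinh\log\eta=\sqrt{uv}$, this member has $|Y|\le\sqrt{v(v-u)}<v$. It is therefore determined by $Y\bmod 2v$. This proves part 2.

For part 3, we have $2|k|\log\eta\le2|\theta|$ and $\exp|\theta|\le2\cosh\theta\le2X\sqrt v$. ∎

### The base solution

From now on, $a<b<c<d$ is an irregular quadruple. Put
$$x=\sqrt{ad+1},\qquad y=\sqrt{bd+1},\qquad z=\sqrt{cd+1},\qquad H=\max\{1000,\,3\log d\},$$
$$\alpha=s+\sqrt{ac},\qquad\beta=t+\sqrt{bc},\qquad\gamma=r+\sqrt{ab}.$$

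Apply Lemma 6 to the pairs $(a,c)$ and $(b,c)$. There is a unique $z_0\equiv z\pmod{2c}$ with $|z_0|<c$. There are also integers $x_0,y_0>0$ and $m,n$ such that
$$x\sqrt c+z\sqrt a=(x_0\sqrt c+z_0\sqrt a)\,\alpha^{2m},\qquad y\sqrt c+z\sqrt b=(y_0\sqrt c+z_0\sqrt b)\,\beta^{2n}. \tag{4}$$
Since $z>c$, we have $m,n\ge1$. The number $e=(z_0^2-1)/c$ is an integer with $0\le e<c$, and
$$x_0^2=ae+1,\qquad y_0^2=be+1,\qquad z_0^2=ce+1.$$
In particular, $e\ne a,b$.

Lemma 6(1) for the pair $(b,c)$ gives $y\equiv y_0\pmod{2b}$. Lemma 6(2) for the pair $(a,b)$ then gives a third equation with the same base solution:
$$x\sqrt b+y\sqrt a=(x_0\sqrt b+y_0\sqrt a)\,\gamma^{2l},\qquad l\ge1. \tag{5}$$

By Lemma 6(3), each of $\gamma^{2l},\alpha^{2m},\beta^{2n}$ is at most $4d^3$. Since $\alpha,\beta,\gamma\ge2+\sqrt3$ and $\log(2+\sqrt3)>1.3$, we get
$$2l,\ 2|m|,\ 2|n|\le H-1. \tag{6}$$

The quadruple has exactly one of the following types.

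- **Type I:** $e=0<d_-$.
- **Type II:** $e=d_-$.
- **Type III:** $e>0$ and $e\neq d_-$.

In type III, $\{a,b,e,c\}$ is itself an irregular quadruple, with largest element $c$.

### Expansions

For $\lambda>0$ and $\rho=\sqrt{\lambda+1}$, define $P_k,Q_k$ by
$$(\rho\pm\sqrt\lambda)^k=P_k(\lambda)\pm Q_k(\lambda)\sqrt\lambda .$$
Then $P_{-k}=P_k$ and $Q_{-k}=-Q_k$. The binomial theorem gives
$$P_{2k}=1+2k^2\lambda+\tfrac23k^2(k^2-1)\lambda^2+\cdots,\qquad Q_{2k}=\rho\bigl(2k+\tfrac43k(k^2-1)\lambda+\cdots\bigr), \tag{7}$$
$$P_k=\rho\bigl(1+\tfrac12(k^2-1)\lambda+\cdots\bigr),\qquad Q_k=k+\cdots\qquad(k\text{ odd}). \tag{8}$$
The dots denote finitely many higher powers of $\lambda$ with integer coefficients.

By (4),
$$z=z_0P_{2m}(ac)+cx_0Q_{2m}(ac)=z_0P_{2n}(bc)+cy_0Q_{2n}(bc). \tag{9}$$
Reducing modulo $c^2$ gives
$$2\bigl(az_0m^2+sx_0m-bz_0n^2-ty_0n\bigr)\equiv0\pmod c. \tag{10}$$

Equations (4), (9) and (10) remain true if the signs of $z,z_0,m,n$ are all reversed. We use this freedom in Sections 4 and 5 only.

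Finally, put
$$\mu=\frac{x_0/\sqrt a+z_0/\sqrt c}{y_0/\sqrt b+z_0/\sqrt c}.$$
With $z>0$, dividing the two equations in (4) gives
$$\mu\alpha^{2m}\beta^{-2n}=\frac{\sqrt{d+1/a}+\sqrt{d+1/c}}{\sqrt{d+1/b}+\sqrt{d+1/c}} .$$
Hence
$$0<\mu\alpha^{2m}\beta^{-2n}-1<\frac1{4d}. \tag{11}$$

## 4. Type I

**Proposition 7.** *A quadruple of type I has $c\le H^{20}$.*

*Proof.* Suppose $c>H^{20}$. After reversing signs if necessary, we have $x_0=y_0=z_0=1$ and $mn\ne0$. By (10), there is an integer $j$ with
$$2(am^2+sm-bn^2-tn)=jc. \tag{12}$$

*Case 1: $c\ge16H^2b$.* Then $t<1.1\sqrt{bc}\le0.275\,c/H$. So $|j|c\le bH^2/2+2tH<c$, and $j=0$. Put $D=bn^2-am^2=sm-tn$. Expanding $(sm-tn)(sm+tn)$ gives
$$D\,(c+sm+tn)=m^2-n^2 .$$
Since $c+sm+tn>c/2>H^2$, this forces $D=0$ and $m^2=n^2$. Then $a=b$, a contradiction.

*Case 2: $c<16H^2b$.* Put $g=d_->0$ and $f=\sqrt{ag+1}$. From $c>4abg$ we get $c>12b$ and $ag<4H^2$. Consequently
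$$f<2.1H,\qquad a+g\le f^2<5H^2,\qquad s<2.1H\sqrt c .$$
The relation $\Phi(a,g,b,c)=0$ says that $2ft=b+c-a-g$. Multiplying (12) by $f$ therefore gives $Ac+Bb=C$, where
$$A=jf+n,\qquad B=n(2fn+1)\ne0,\qquad C=2f(am^2+sm)+n(a+g).$$
By (6), $|B|<2H^3$ and
$$|C|\le4.2H^5+4.41H^3\sqrt c+2.5H^3<5H^3\sqrt c .$$
Hence also $|A|\le(|B|b+|C|)/c<2H^3$.

Apply Lemma 3 with $(p,q,v,w)=(a,g,b,c)$ and $T=2H^3$. It gives
$$c\le25H^2\cdot2H^3\cdot6H^3\sqrt c=300H^8\sqrt c .$$
This contradicts $c>H^{20}$. ∎

## 5. Type II

In this section $e=d_-$. We have
$$r^2s^2-a^2t^2=a(b+c-a)+1>0,\qquad r^2t^2-b^2s^2=b(a+c-b)+1>0 .$$
So by (1), after reversing signs if necessary,
$$x_0=rs-at,\qquad y_0=rt-bs,\qquad z_0=st-cr .$$
Put $L=2l-1$, $M=2m-1$ and $N=2n-1$. Then (4) and (5) become
$$\begin{aligned}
x\sqrt b+y\sqrt a&=(s\sqrt b+t\sqrt a)\,\gamma^L,\\
x\sqrt c+z\sqrt a&=(r\sqrt c+t\sqrt a)\,\alpha^M,\\
y\sqrt c+z\sqrt b&=(r\sqrt c+s\sqrt b)\,\beta^N .
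\end{aligned}$$
An exponent $\pm1$ would give $d=d_\pm$. Therefore $L\ge3$, and either $M,N\ge3$ or $M,N\le-3$. By (6), $|L|,|M|,|N|\le H$. Comparing coefficients gives
$$\begin{aligned}
x&=sP_L(ab)+atQ_L(ab)=rP_M(ac)+atQ_M(ac),\\
y&=tP_L(ab)+bsQ_L(ab)=rP_N(bc)+bsQ_N(bc),\\
z&=tP_M(ac)+crQ_M(ac)=sP_N(bc)+crQ_N(bc).
\end{aligned} \tag{13}$$

Define
$$\phi(X,Y)=X(X+1)-(Y+1).$$

**Lemma 8.** *The following congruences hold:*
$$\phi(L,M)\,b-\phi(M,L)\,c-(L-M)\,e\equiv0\pmod a, \tag{A}$$
$$\phi(L,N)\,a-\phi(N,L)\,c-(L-N)\,e\equiv0\pmod b, \tag{B}$$
$$\phi(M,N)\,a-\phi(N,M)\,b-(M-N)\,e\equiv0\pmod c. \tag{C}$$

*Proof.* By (8), the last line of (13) gives
$$st\Bigl(1+\tfrac{M^2-1}2ac\Bigr)+crM\equiv st\Bigl(1+\tfrac{N^2-1}2bc\Bigr)+crN\pmod{c^2}.$$
Subtract the two sides, divide by $c$ and multiply by $2st$. Since $s^2t^2\equiv1\pmod c$, we obtain
$$(M^2-1)a-(N^2-1)b+2rst\,(M-N)\equiv0\pmod c .$$
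Substituting $2rst=a+b+c+2abc-e$ gives (C).

In the same way, (A) follows from the first line of (13) modulo $a^2$, and (B) follows from the second line modulo $b^2$. ∎

**Lemma 9.**

1. *If $M,N\ge3$, then $L>M>N$ and $M<2N$.*
2. *The numbers $\phi(L,M)$, $\phi(L,N)$, $\phi(M,N)$ and $\phi(N,M)$ are positive.*
3. *If $c\le4r(a+r)(b+r)$, then $\phi(M,L)$ and $\phi(N,L)$ are also positive.*

*Proof.* (1) For odd $k\ge3$, both $P_k(\lambda)/\sqrt{\lambda+1}$ and $Q_k(\lambda)$ are strictly increasing in $k$ and in $\lambda$. Since $ab<ac<bc$, the first and third lines of (13) give $L>M>N$.

Next, $z>tP_M(ac)>t\alpha^M/2$. On the other hand,
$$2z\sqrt b<y\sqrt c+z\sqrt b<2r\sqrt c\,\beta^N,$$
and $r^2c/b\le(a+1)c<t^2$. So $z<t\beta^N$. Since $\beta<2c<\alpha^2/2$, we get $\alpha^M<2\beta^N<\alpha^{2N}$.

(2) If $M,N\ge 3$, this follows from part 1. If $M,N\le-3$, it is immediate from the definition of $\phi$.

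(3) For $c^*=4r(a+r)(b+r)$ one has
$$ac^*+1=(2r(a+r)-1)^2,\qquad bc^*+1=(2r(b+r)-1)^2 .$$
Since $c\le c^*$ and $a<r<b$, it follows that $\alpha<8r^2$ and $\beta<8rb$. Also
$$\gamma^3=8r^3-6r-\gamma^{-3}>8r(r^2-1)=8rab .$$
As $r\ge2$, we conclude that $\sqrt2\,\alpha<\gamma^3$ and $\beta<\gamma^3$.

The Pell equations give $y_0\sqrt a<x_0\sqrt b$, $|z_0|\sqrt a<x_0\sqrt c$ and $|z_0|\sqrt b<y_0\sqrt c$. Hence (4) and (5) yield
$$\begin{aligned}
\tfrac12x_0\gamma^{2l}&<x_0P_{2l}(ab)+ay_0Q_{2l}(ab)=x=x_0P_{2m}(ac)+az_0Q_{2m}(ac)<x_0\alpha^{2|m|},\\
y_0\gamma^{2l}&<y_0P_{2l}(ab)+bx_0Q_{2l}(ab)=y=y_0P_{2n}(bc)+bz_0Q_{2n}(bc)<y_0\beta^{2|n|}.
\end{aligned}$$
Thus $l<3|m|$ and $l<3|n|$. This gives $L+1<3|M+1|\le M(M+1)$, and likewise $L+1<N(N+1)$. ∎

**Proposition 10.** *A quadruple of type II has $c\le H^{20}$.*

*Proof.* Suppose $c>H^{20}$. Every value of $\phi$ in Lemma 8 has absolute value at most $(H+1)^2<1.1H^2$. Write (C) as
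$$\phi(M,N)\,a-\phi(N,M)\,b-(M-N)\,e=jc. \tag{14}$$

We will use Lemma 5 in the following form.

> $(*)$ If $u>H^5$ and the four coefficients in Lemma 5 have absolute value at most $4H^2$, then $A_1B_2=A_2B_1$.

This holds because $4|A_1B_2-A_2B_1|\le128H^4<u$.

*Case 1: $e=0$.* Then $\{a,b,c\}$ is an Euler triple, with $c=a+b+2r<4b$. By Lemma 9, all six values of $\phi$ are positive. We have $|j|<1.1H^2$, and (14) becomes
$$\bigl(\phi(M,N)-j\bigr)a-\bigl(\phi(N,M)+j\bigr)b-2jr=0 .$$
These coefficients have absolute value at most $3H^2$.

If the coefficient of $b$ is nonzero, then $b\le6H^2r\le6H^2\sqrt{2ab}$, so $b\le72H^4a$. If it is zero, then $j\ne0$, so $r\le3H^2a$ and $b\le9H^4a$. In either case $c<288H^4a$, and so $b>a>H^5$.

Apply $(*)$ to (14) and (B) modulo $b$, and then to (14) and (A) modulo $a$. This gives
$$j\,\phi(L,N)=\phi(M,N)\,\phi(N,L),\qquad j\,\phi(L,M)=-\phi(N,M)\,\phi(M,L).$$
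The first equation forces $j>0$ and the second forces $j<0$, a contradiction.

*Case 2: $e>0$.* Now $\{a,b,e,c\}$ is a regular quadruple. The absolute values of the three coefficients on the left of (14) sum to at most $T=3H^2$. If $j\neq0$, Lemma 4 gives $c\le T^4$, which is false. So $j=0$.

If $M=N$, then (14) reads $(M^2-1)(a-b)=0$, which is impossible. So $M\ne N$. By Lemma 9(2), all three coefficients on the left of (14) are nonzero.

Let $e'$ be the number $d_-$ attached to the triple $\{a,b,e\}$. By (2),
$$c+e'=2(a+b+e)+4abe .$$
Suppose $e'>0$. Apply Lemma 4 to the relation (14) and the regular quadruple $\{a,b,e,e'\}$, whose largest element is $w=\max\{b,e\}$. We get $w\le T^4$ and $4\min\{a,e\}<T$. Therefore
$$c\le6w+Tw^2\le2T^9<H^{20},$$
a contradiction. Hence $e'=0$. So $\{a,b,e\}$ is an Euler triple, and
$$e=a+b\pm2r,\qquad c=2(a+b+e)+4abe\le4r(a+r)(b+r). \tag{15}$$
By Lemma 9, all six values of $\phi$ are again positive.

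Equation (14) now reads
$$(M^2-1)a-(N^2-1)b=\pm2(M-N)r,$$
so $8b\le H^2a+4H\sqrt{2ab}$. This forces $b\le H^2a$. Then (15) gives $c\le32ab^2\le32H^4a^3$, and so $b>a>H^5$.

Modulo $a$ we have $c\equiv2(b+e)$. Thus (A) and (14) become
$$\bigl(\phi(L,M)-2\phi(M,L)\bigr)\,b-\bigl(2\phi(M,L)+L-M\bigr)\,e\equiv0\pmod a,$$
$$\phi(N,M)\,b+(M-N)\,e\equiv0\pmod a .$$
By $(*)$, their determinant vanishes. After rearranging, this says
$$(M-N)\,\phi(L,M)+2\,\phi(M,L)\,(N^2+2N-2M-1)+(L-M)\,\phi(N,M)=0. \tag{16}$$
The same argument with (B) and (14) modulo $b$ gives
$$(N-M)\,\phi(L,N)+2\,\phi(N,L)\,(M^2+2M-2N-1)+(L-N)\,\phi(M,N)=0. \tag{17}$$

If $M,N\ge3$, then Lemma 9(1) gives $L>M>N$ and $N^2+2N-2M-1\ge(N-1)^2$. So all three terms of (16) are positive.

If $M,N\le-3$, then all three terms of (16) are positive when $M>N$, and all three terms of (17) are positive when $M<N$.

Every case gives a contradiction. ∎

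## 6. Type III

We return to the normalization $z>0$ and $m,n\ge1$.

**Lemma 11.** *Every irregular quadruple has $(m,n)\ne(1,1)$ and $d>c^3$. A quadruple of type III has $d>c^9$.*

*Proof.* Suppose $m=n=1$. Write
$$(x_0\sqrt c+z_0\sqrt a)\,\alpha=x_1\sqrt c+z'\sqrt a,\qquad (y_0\sqrt c+z_0\sqrt b)\,\beta=y_1\sqrt c+z''\sqrt b,$$
where $x_1,y_1>0$. Then
$$z=sz'+cx_1=tz''+cy_1,\qquad z_0=sz'-cx_1=tz''-cy_1 .$$
So $x_1=y_1$ and $sz'=tz''$. Put $k=x_1^2-1$. The Pell equations give $z'^2=1+ck/a$ and $z''^2=1+ck/b$. Hence
$$(ac+1)(1+ck/a)=(bc+1)(1+ck/b),$$
which forces $k=ab$. Then $z=cr\pm st$ and $d=d_\pm$, a contradiction.

Next, let $Y_i$ be the second coordinate of the solution obtained from $(x_0,z_0)$ by $\alpha^{2i}$. The $Y_i$ increase and are congruent modulo $2c$, so $Y_1\ge z_0+2c>c$. For $i\ge1$,
$$Y_{i+1}=(4ac+2)Y_i-Y_{i-1}>cY_i .$$
Therefore $z>c^m$, and likewise $z>c^n$. It follows that
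$$d>c^{2\max\{m,n\}-1}\ge c^3. \tag{18}$$

Now suppose the quadruple has type III. Applying (18) to the irregular quadruple $\{a,b,e,c\}$ gives $c>b^3$. The number $\mu$ is one of the two numbers
$$\frac{\sqrt{e+1/a}\pm\sqrt{e+1/c}}{\sqrt{e+1/b}\pm\sqrt{e+1/c}} .$$
Both exceed $1$, and their product is $\frac{b(c-a)}{a(c-b)}$. Put $\delta=(b-a)/a$ and $q=\beta^2/\alpha^2$. Then
$$1<\mu<(1+\delta)(1+\delta/2),\qquad 1+0.9\,\delta\le t^2/s^2<q<b/a .$$
In particular $\mu<q^2$.

If $m\le n$, then $n\ge2$ and $\mu\alpha^{2m}\beta^{-2n}\le\mu q^{-2}<1$, contrary to (11). So $m>n$, and (11) gives
$$2>\alpha^2q^{-n}>4c\,b^{-n}.$$
Since $c>b^3$, we get $n\ge4$ and $m\ge5$. Now (18) gives $d>c^9$. ∎

**Proposition 12.** *A quadruple of type III has $c\le w^5H^9$, where $w=\max\{b,e\}$.*

*Proof.* Suppose $c>w^5H^9$. We have $x_0,y_0\le w$ and $|z_0|,s,t\le\sqrt{2wc}$. Put
$$D=am^2-bn^2,\qquad G=(m^2-1)a,\qquad G'=(n^2-1)b .$$
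Each has absolute value at most $wH^2/4$. The left side of (10) has absolute value at most
$$2\sqrt{2wc}\,(wH^2/4+wH)<c .$$
It therefore vanishes:
$$ty_0n=sx_0m+z_0D. \tag{19}$$

Now reduce (9) modulo $c^3$, using (7). The terms of first order in $c$ cancel by (19), and we obtain
$$2\bigl[G\,(az_0m^2+2sx_0m)-G'\,(bz_0n^2+2ty_0n)\bigr]\equiv0\pmod c .$$
By (19), this says that $c\mid2(z_0E+sF)$, where
$$E=Gam^2-G'bn^2-2G'D,\qquad F=2(G-G')\,x_0m .$$
Both $|E|$ and $|F|$ are at most $w^2H^4/4$.

Since $z_0^2\equiv s^2\equiv1\pmod c$, we get $c\mid2(E^2-F^2)$. The size bounds then force $F=\pm E$, so $c\mid2E(z_0\pm s)$. But
$$|2E(z_0\pm s)|\le\sqrt{2w^5H^8c}<c,$$
and $|z_0|\ne s$ because $e\ne a$. Hence $E=F=0$.

From $F=0$ we get $G=G'$, and so $D=a-b\ne0$. Then $0=E=-GD$ gives $G=G'=0$. Thus $m=n=1$, contrary to Lemma 11. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** Propositions 7 and 10 cover types I and II.

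Suppose the quadruple has type III. The irregular quadruple $\{a,b,e,c\}$ has largest element $c$ and second largest element $w=\max\{b,e\}$. Its parameter $\max\{1000,3\log c\}$ is at most $H$.

If this smaller quadruple has type I or II, then $w\le H^{20}$. Proposition 12 gives $c\le H^{109}$.

If it has type III, then $c>w^9$ by Lemma 11. Proposition 12 gives $c\le c^{5/9}H^9$, so $c<H^{21}$. ∎

For Theorem 1 we use Matveev's theorem [13], in the form given in [6, Theorem 9.4]. Here $h$ denotes the absolute logarithmic height.

> Let $\gamma_1,\dots,\gamma_k$ be positive elements of a real number field of degree $D$. Let $b_1,\dots,b_k$ be integers with $|b_i|\le B$, and let $A_i\ge\max\{Dh(\gamma_i),|\log\gamma_i|,0.16\}$. If $\Gamma=\gamma_1^{b_1}\cdots\gamma_k^{b_k}-1\ne0$, then
> $$\log|\Gamma|>-1.4\cdot30^{k+3}k^{4.5}D^2(1+\log D)(1+\log B)\,A_1\cdots A_k .$$

**Proof of Theorem 1.** We show that $H<10^{29}$. We may assume $H=3\log d>1000$.

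Apply Matveev's theorem to $\Gamma=\alpha^{2m}\beta^{-2n}\mu-1$ in the quartic field $\mathbb Q(\sqrt{ac},\sqrt{bc})$. By (6) we may take $B=H$.

The numbers $\alpha$ and $\beta$ are quadratic units smaller than $2c$, so we may take $A_1=A_2=2\log(2c)$. Moreover,
$$\mu=\frac{x_0\sqrt{bc}+z_0\sqrt{ab}}{y_0\sqrt{ac}+z_0\sqrt{ab}}$$
is a quotient of two algebraic integers whose conjugates all have absolute value at most $2c^2$. Hence $h(\mu)\le\log(2c^2)$. Since $|\log\mu|\le4h(\mu)$, we may take $A_3=8\log(2c)$.

Together with (11), the theorem gives
$$\log d<5.5\cdot10^{12}\cdot32\,(\log2c)^3\,(1+\log H).$$
By Theorem 2, $\log2c\le110\log H$. Also $1+\log H\le1.15\log H$. Therefore
$$H<8.2\cdot10^{20}\,(\log H)^4 .$$
The function $H/(\log H)^4$ is increasing for $H\ge1000$, and it exceeds $5\cdot10^{21}$ at $H=10^{29}$. So $H<10^{29}$.

It follows that $\log d<10^{29}$ and $c\le H^{109}<10^{3200}$. ∎
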